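\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,vmargin=3.2cm,hmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}

\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ct}[1]{\left\langle #1\right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{\bf Exact enumeration of self-overlapping lattice polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count by perimeter the discs immersed in the square lattice, which are Ferrari's discrete model of flat Jackiw--Teitelboim gravity. We treat both the discs with arbitrary boundary angles and those with no angle larger than $3\pi/2$. In each case, invariants in the sense of Tutte reduce the functional equations to finitely many conditions on one Laurent polynomial. The number of discs of perimeter $n$ is of order $\mu^n n^{-3}(\log n)^{-2}$, with an explicit $\mu$, and the area of a uniform disc divided by $n\log^2n$ converges to a constant.
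\end{abstract}

\section{Introduction}

In the 1960s, Titus \cite{Titus} and Blank \cite{Blank} characterised the closed plane curves that bound an immersed disc. These curves are now called \emph{self-overlapping} \cite{SVW}, and one of them may bound several different discs. On the square lattice, immersed discs are the quadrangulations of the disc whose inner vertices all have degree $4$.

Among these discs are the self-avoiding polygons, whose enumeration is a notorious open problem. The classical solvable families of polygons are obtained by imposing convexity or a preferred direction, see \cite{Gut}. Immersed discs modify the problem in the opposite way. They keep all the symmetries of the lattice, and only ask for injectivity to hold locally.

The question of counting them was put forward by Ferrari \cite{Fe1,Fe2}, as a microscopic definition of Jackiw--Teitelboim gravity with zero curvature. In this theory one sums over flat metrics on the disc, and only the boundary fluctuates. From a continuum description, Ferrari predicted that the area grows like $n^{2\nu}$ with the perimeter $n$, where $\nu=1/2$. The value expected for self-avoiding polygons is $3/4$. Motivated by this question, Budd \cite{Budd} counted the subclass of \emph{rigid} quadrangulations, which represent the combinatorial types of generic rectilinear discs. To our knowledge, neither the generating series nor the growth constant of the full model has been determined.

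\subsubsection*{Main results}

We solve this problem with the method of invariants that Albenque, M\'enard and Schaeffer \cite{AMS} applied to Ising triangulations. Complete definitions are in Section~\ref{sub:def}. A \emph{flat disc} is a disc immersed in $\mathbb Z^2$, considered up to translation. Its angles along the boundary are arbitrary positive multiples of $\pi/2$. It is \emph{locally simple} if they all belong to $\{\pi/2,\pi,3\pi/2\}$, and its boundary vertices are then called \emph{convex}, \emph{straight} or \emph{concave} accordingly. We write $\cF$ for the family of flat discs and $\cS$ for that of locally simple ones. Let $f_n$ and $s_n$ be their numbers of elements of perimeter $n$, which vanish unless $n\geq4$ is even.

For a disc of $\cS$, let $c$ be its number of convex vertices, and let $h$ and $v$ be its numbers of straight vertices on horizontal and on vertical sides. We set
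\[
S(x,y,\kappa)=\sum_{\cS}x^hy^v\kappa^c .
\]
Throughout the paper $X=z+1/z$ and $Y=w+1/w$, and $\ct{\cdot}$ is the constant term in $z$ and $w$.

\begin{theo}\label{th:exact}
\begin{enumerate}
\item Let $R\in1+t\mathbb Q[[t]]$ be the unique series such that $\ct{\log(R-tX-tY)}=0$. Then $R=1+2t^2+\sum_n(n-1)f_nt^n$. Equivalently, for $n\geq4$,
\begin{equation}\label{eq:fn}
f_n=-\frac1{(n-1)^2}\,[p^n]\exp\Big(-(n-1)\sum_{j\geq1}\binom{2j}{j}^2\frac{p^{2j}}{2j}\Big).
\end{equation}
\item There is a unique Laurent polynomial $K=K_{00}+K_{10}X+K_{01}Y+K_{11}XY$ with coefficients in $\mathbb Q[[x,y,\kappa]]$, equal to $1$ at $x=y=\kappa=0$, such that
\begin{equation}\label{eq:K}
\ct{\log K}=0,\quad \ct{z\log K}=-x,\quad \ct{w\log K}=-y,\quad \ct{zw\log K}=-\kappa .
\end{equation}
It satisfies $S=(1+x^2)(1+y^2)-4xy\kappa+2\kappa^2-K_{00}$.
\end{enumerate}
\end{theo}

Formula \eqref{eq:fn} gives $1,2,7,32,172$ for $n=4,6,8,10,12$. The two families turn out to have the same exponents.

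\begin{theo}\label{th:asym}
Let $G$ be Catalan's constant. As $n\to\infty$ through even values,
\[
f_n\sim\frac{8\pi\,e^{4G(n-1)/\pi}}{n^3\log^2n}
\qquad\text{and}\qquad
s_n\sim\frac{C\,\mu^n}{n^3\log^2n},
\]
where $C>0$ is explicit and $\mu=1/t$ is given by the unique solution with $r>1$ of
\begin{equation}\label{eq:mu}
t=\frac{r^2+1}{r^2-1}\Big(1-\frac{4\arctan r}{\pi r}\Big),\qquad (r^2-1)\,t^2=2t-2+\frac4\pi .
\end{equation}
For every $\theta>0$, an estimate of the same form holds when each disc of $\cS$ has weight $\theta^c$. None of the corresponding series is D-finite.
\end{theo}

Numerically, $e^{4G/\pi}\approx3.2099$ and $\mu\approx2.7228$. For comparison, the growth constant of self-avoiding polygons is estimated at $2.638$. Our last result confirms the exponent $\nu=1/2$ and identifies a logarithmic correction.

\begin{theo}\label{th:area}
Let $A_n$ be the area of a uniform flat disc of perimeter $n$. Then
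\[
\frac{A_n}{n\log^2n}\longrightarrow\frac1{8\pi^2}\qquad\text{in }L^2 .
\]
For a disc of $\cS$ sampled with weight $\theta^c$, the same holds with limit $1/(8\pi^2\tau)$, where $\tau$ is defined in \eqref{eq:tau}.
\end{theo}

Let us describe what we take from \cite{AMS}. There, an equation with two catalytic variables is reduced by building invariants, that is, quantities taking the same value at two roots of the kernel. A control of the poles then forces one invariant to be a polynomial in another. The method goes back to Tutte \cite{Tutte} and to Bernardi and Bousquet-M\'elou \cite{BBM}. We cut a disc into rows, and the two catalytic variables record the lengths of the two sides of a row. As these lengths are equal, the variables occur as $z$ and $1/z$, and $X$ is a first invariant. The main step is to find further invariants in the nonlinear equations, and to show that they are affine functions of $X$. For the asymptotics, we also borrow from \cite{AMS} the idea of constraining Puiseux exponents by a priori bounds, see Lemma~\ref{lem:transfer}.

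\subsubsection*{Connection with other works}

The closest result is that of Budd \cite{Budd}. He relates rigid quadrangulations bijectively to labelled quadrangulations counted by Bousquet-M\'elou and Elvey Price \cite{BE1,BE2}, whose growth constant is $4\pi$ and for which a factor $\log^{-2}n$ already appears. In a lattice disc, corners can be aligned with each other, so the generic types do not suffice. Our proofs do not use these results.

Gluing a half-infinite cylinder to each boundary edge turns a flat disc into a meromorphic differential on the sphere, with one zero and with simple poles of prescribed residues. Such differentials were counted by Sugiyama \cite{Sug}, Gendron and Tahar \cite{GT}, and Chen and Prado \cite{CP}. Their inclusion--exclusion formulas resemble \eqref{eq:fn}. We expect that they give another route to the first part of Theorem~\ref{th:exact}, although we have not seen this link made. They do not keep track of the angles, and so do not apply to $\cS$. The series $R$ also occurs as a mirror map, see \cite{GRZ}.

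Finally, we count discs and not their boundary curves, as in Ferrari's model. We do not treat nonzero curvature, and we do not construct a scaling limit.

\tableofcontents

\section{Enumerative results}

\subsection{Flat discs: definitions and decomposition into rows}\label{sub:def}

Consider a planar map whose outer face is bounded by a simple cycle, which has at least one inner face, and whose inner faces and inner vertices all have degree $4$. Making each inner face a unit square produces a Euclidean metric without interior conical point. The disc is simply connected, so there is an orientation-preserving map to the plane that sends faces onto squares of $\mathbb Z^2$ and is locally injective in the interior. It is unique up to translations and quarter turns. A \emph{flat disc} is the quadrangulation together with this map, up to translation. Its \emph{perimeter} is its number of boundary edges, and its \emph{area} is its number of squares.

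A flat disc has no nontrivial automorphism, because an automorphism fixes an interior point, near which the map to the plane is injective. In particular, there are $nf_n/4$ such quadrangulations of perimeter $n$ rooted on the boundary. By the Gauss--Bonnet formula, a disc of $\cS$ has $c-4$ concave vertices, so that its perimeter satisfies
\begin{equation}\label{eq:perim}
n+4=h+v+2c .
\end{equation}

A \emph{row} is a maximal sequence of squares glued along vertical edges. It is a rectangle of height $1$ whose two ends are boundary edges. Its top and bottom are called its \emph{sides}. A \emph{chord} is a maximal horizontal path of inner edges whose intermediate vertices are inner vertices.

\begin{lemm}\label{lem:rows}
Cutting along the chords is a bijection between flat discs and finite trees of rows, in which adjacent rows are glued along a segment of the top of one and of the bottom of the other, and the segments used on a given side have no common edge. The disc is locally simple if and only if:
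\begin{enumerate}
\item[(a)] two chords on the same side of a row are separated by at least one boundary edge;
\item[(b)] at each endpoint of a chord, at least one of the two adjacent rows ends.
\end{enumerate}
\end{lemm}

\begin{proof}
The vertical edges at an inner vertex are inner edges, so the squares above a chord belong to a single row, and so do those below. The endpoints of a chord lie on the boundary. Each chord therefore separates the disc, and the rows form a tree. Conversely, gluing two discs along a segment gives a disc. The intermediate vertices of the segment have degree $4$, and its endpoints remain on the boundary.

At a boundary vertex, each incident row contributes an angle $\pi/2$ if it ends there and $\pi$ otherwise. If two chords or more end at the vertex, then two of them are adjacent on a side and the angle is at least $2\pi$. If exactly one does, the angle is less than $2\pi$ precisely when (b) holds. If none does, the angle is at most $\pi$.
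\end{proof}

\subsection{Invariants}

The variable $z$ marks the length along a side. A disc with a row of length $\ell$ has perimeter at least $2\ell+2$, as each column through this row ends with two boundary edges. Hence all the series below are power series in $t$, or in $x,y,\kappa$, whose coefficients are Laurent polynomials in $z$.

For such a series we write $\bar f(z)=f(1/z)$, and $[f]_{>0}$ for the part with positive powers of $z$. We write $f\equiv g$ if $[f-g]_{>0}=0$. This relation is preserved when both sides are multiplied by a series without positive powers. An \emph{invariant} is a series $I$ with $\bar I=I$.

\begin{lemm}\label{lem:inv}
An invariant $I$ with $I\equiv0$ does not depend on $z$. An invariant $I$ with $I/z\equiv0$ is an affine function of $X$.
\end{lemm}

\begin{proof}
The coefficients of $z^j$ and $z^{-j}$ in $I$ are equal.
\end{proof}

\subsection{Discs with arbitrary angles}\label{sub:F}

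\begin{proof}[Proof of the first part of Theorem~\ref{th:exact}]
Each boundary edge has weight $t$.

\medskip\noindent\textbf{1. A functional equation.}
Let $C_j$ be the series of the trees of rows that can be glued above a chord of length $j$. By reflection, it also counts those that can be glued below. Put $C(z)=\sum_{j\geq1}C_jz^j$ and $\ph=1-tz-C(z)$. A side is a sequence of boundary edges and chords. Together with everything glued to it, it is therefore counted by $1/\ph$.

The row above a chord has two ends, a top side, and two possibly empty pieces of bottom side around the chord. The length of the chord is that of the top minus those of the two pieces. Hence
\begin{equation}\label{eq:C}
C=t^2\big[\ph^{-1}\bar\ph^{-2}\big]_{>0}.
\end{equation}

\noindent\textbf{2. An invariant.}
Equation \eqref{eq:C} says that $\ph+tz+t^2\ph^{-1}\bar\ph^{-2}\equiv0$. Multiply by $\bar\ph$, and note that $z\bar\ph\equiv X$. With $M=\ph\bar\ph$, we get $M+t^2/M+tX\equiv0$. The left-hand side is an invariant, so by Lemma~\ref{lem:inv} it is a series $R$ in $t$ alone. With $W=t/M$, this reads
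\[
R-tX-tY=\ph\bar\ph\,(1-Ww)(1-W/w).
\]
The logarithm of each of the four factors has constant term zero. So $R$ satisfies the equation of the theorem, which determines its coefficients inductively.

\medskip\noindent\textbf{3. Back to discs.}
Taking constant terms in the definition of $R$ gives
\[
R=1+2t^2+2tC_1+\sum_{j\geq1}C_j^2+t^2\sum_{\ell\geq1}\big([z^\ell]\ph^{-1}\big)^2 .
\]
The last three terms count discs with a marked horizontal boundary edge, chord and row respectively. A disc with $i$ rows has $i-1$ chords and $n-2i$ horizontal boundary edges. It is thus counted $n-1$ times.

Finally, put $p=t/R$. Then $\log R=\mathcal L(p)$, where $\mathcal L(p)=\sum_{j\geq1}\binom{2j}j^2p^{2j}/(2j)$, so that $t=pe^{\mathcal L(p)}$. Lagrange inversion applied to $[t^n]R=[t^{n-1}]p^{-1}$ yields \eqref{eq:fn}.
\end{proof}

\subsection{Locally simple discs}\label{sub:S}

\begin{proof}[Proof of the second part of Theorem~\ref{th:exact}]
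The weights $x,y,\kappa$ are now carried by the vertices.

\medskip\noindent\textbf{1. A system of functional equations.}
Let $\alpha(z)$ count the complete sides of a row, with everything glued to them and with the weights of their two extreme vertices. Let $P(z)$ count in the same way the pieces of a side that start with a boundary edge and run to the end of the row. The starting vertex of such a piece is not weighted.

Consider a chord on the current side, and the other row adjacent to it. At an endpoint where the current row continues, the other row must end, and the vertex is concave. At an endpoint where the current row ends, there are two cases. Either the other row ends too, which creates a straight vertex of weight $y$. Or it continues with a piece counted by $P$, and the vertex is concave. Set $B=y+\bar P$. A chord that reaches $j\in\{0,1,2\}$ ends of the current row is then counted, with all that lies beyond it, by
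\[
D_j=[\alpha B^j]_{>0}.
\]
In particular $D_0=\alpha$. A run of boundary edges is counted by $E=z/(1-xz)$. An alternating sequence of runs and chords that starts and ends with a run is counted by
\[
\frac{E}{1-\alpha E}=\frac z\ph,\qquad\text{where }\ph=1-xz-z\alpha .
\]
Between the last run and the end of the row there is either a convex vertex or a chord counted by $D_1$. A side without any run is a single chord. Writing $\chi=\ph/z$, we obtain from Lemma~\ref{lem:rows}
\begin{equation}\label{eq:sys}
\chi P=\kappa+D_1,\qquad \alpha=D_2+\frac{(\kappa+D_1)^2}{\chi}=D_2+\chi P^2 .
\end{equation}

\noindent\textbf{2. Two invariants.}
Let $W=y+P+\bar P=P+B$ and $M=\ph\bar\ph$. Both are invariants. Since $\alpha\equiv-\chi$, we have $D_j\equiv-\chi B^j$. The first equation of \eqref{eq:sys}, and then the second, give
\begin{equation}\label{eq:cong}
\chi W\equiv0,\qquad \alpha\equiv\chi(P^2-B^2)=\chi W^2-2\chi WB\equiv\chi W^2 .
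\end{equation}
So $\chi W\equiv0$ and $\chi(1+W^2)\equiv0$. Multiplying by $\bar\ph$ and applying Lemma~\ref{lem:inv}, we find that $MW$ and $M(1+W^2)$ are affine functions of $X$. Therefore
\[
K:=\ph\bar\ph\,(1-Ww)(1-W/w)=M(1+W^2)-MWY
\]
is a linear combination of $1,X,Y,XY$. Moreover
\[
-\log K=-\log\ph-\log\bar\ph+\sum_{j\geq1}\frac{W^j}{j}(w^j+w^{-j}).
\]
As $\ph=1-xz+O(z^2)$ and $P=\kappa z+O(z^2)$, the equations \eqref{eq:K} hold. Their linearisation at $K=1$ is invertible, so they have only one solution.

\medskip\noindent\textbf{3. Back to discs.}
Since $MW=z\,\chi W\bar\ph$ and $\chi W\equiv0$,
\[
K_{11}=-\ct{\chi W}=-\ct{\chi P}-\ct{\chi B}=-\kappa+xy+\ct{\alpha\bar P}.
\]
The series $\ct{\alpha\bar P}$ counts discs with a marked, unweighted convex vertex pointing south-west, as one sees by decomposing at the row of this vertex. Horizontal and vertical reflections preserve the weights, so $\partial_\kappa S=4\ct{\alpha\bar P}$. On the other hand, \eqref{eq:K} implies
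\begin{equation}\label{eq:dK}
\mathrm dK_{00}=\ct{K\,\mathrm d\log K}=-2K_{10}\,\mathrm dx-2K_{01}\,\mathrm dy-4K_{11}\,\mathrm d\kappa .
\end{equation}
Hence $\partial_\kappa(S+K_{00})=4\kappa-4xy$. At $\kappa=0$ we have $S=0$ and, by uniqueness, $K=(1-xz)(1-x/z)(1-yw)(1-y/w)$. Integrating in $\kappa$ ends the proof.
\end{proof}

\begin{rema}
For $x=y=t$ and $\kappa=t^2$, solving \eqref{eq:K} gives $K_{11}=t^6+2t^8+8t^{10}+36t^{12}+\cdots$. This agrees with a direct count of south-west convex vertices in the $1,2,7,28$ locally simple discs of perimeter $4,6,8,10$.
\end{rema}

\section{Asymptotic number of flat discs}

We treat the two families together. For $\cF$ we put $K=R-tX-tY$ and let $\cP$ be the space of constants. For $\cS$ we fix $\theta>0$, put $x=y=t$ and $\kappa=\theta t^2$, and let $\cP$ be spanned by $1,X,Y,XY$. By \eqref{eq:perim}, a disc of $\cS$ then has weight $\theta^ct^{n+4}$. The following facts hold in both cases.
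\begin{itemize}
\item The polynomial $K=K_t$ is symmetric in $z$ and $w$ (by uniqueness, for $\cS$), and
\begin{equation}\label{eq:fact}
K=M(1-Ww)(1-W/w),\qquad M=\ph\bar\ph .
\end{equation}
\item The series $1-\ph$ and $W$ have nonnegative coefficients. The monomial $tz$ occurs in the first, and the monomials $t$, $t^2z$, $t^2/z$ occur in the second.
\item The equations defining $K$ prescribe $\ct{\psi\log K}$ for $\psi\in\cP$, and $K$ varies in a translate of $\cP$. Their Jacobian is the bilinear form $\ct{\psi_1\psi_2/K}$ on $\cP$.
\end{itemize}
From now on $\ct\cdot$ is also read as the average over the torus $|z|=|w|=1$, and $\ct\cdot_w$ is the average over $w$ only. We write $z=e^{\mathrm ia}$ with $a\in[-\pi,\pi]$, and $\xi=2-X$, $\zeta=2-Y$.

\bigskip
\noindent\textbf{Main steps of the proof of Theorem~\ref{th:asym}}\\
The Jacobian is positive definite as long as $K$ is positive on the torus, so a positive singularity can only occur when $K$ acquires a zero. We locate this point in Section~\ref{sub:crit} and expand $K$ around it in Section~\ref{sub:exp}. In Section~\ref{sub:transfer} we show that, apart from the opposite point, the rest of the circle of convergence is negligible.

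\subsection{The critical point}\label{sub:crit}

By the implicit function theorem, $K_t$ converges near $t=0$. Let $t_c$ be the supremum of the $T$ such that $K_t$ has an analytic continuation along $[0,T)$ that is positive on the torus.

\begin{prop}\label{prop:crit}
We have $t_c\leq1$, and $K_t$ is holomorphic for $|t|<t_c$ and continuous for $|t|\leq t_c$. If $|t|\leq t_c$ and $t\neq\pm t_c$, then $|W|<1$ and $K_t\neq0$ on the torus. Finally,
\[
K_{t_c}=k_c(\xi+\zeta+\gamma_c\,\xi\zeta)\qquad\text{with }k_c>0\text{ and }\gamma_c>-1/2 .
\]
\end{prop}

\begin{proof}
When $K$ is positive, its factorisation \eqref{eq:fact} in $w$ with $M>0$ and $|W|<1$ depends analytically on $K$. So $W(1)$ and $\ph(1)=\sqrt{M(1)}$ are analytic in $t\in[0,t_c)$. By Pringsheim's theorem, the series $W(1)$ and $1-\ph(1)$ converge there, and their sums are less than $1$. As $W(1)\geq t$, we get $t_c\leq1$. The series $W$ and $\ph$ thus converge absolutely for $|t|\leq t_c$ and $|z|=1$, and \eqref{eq:fact} gives the first statement.

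Take $t=t_c$. For $z\neq1$ on the unit circle, the monomials listed above force $|W(z)|<1$ and $\operatorname{Re}\ph(z)>0$, so $K(z,w)>0$. By symmetry, $K$ can only vanish at $(1,1)$. In particular $K(1,-1)>0$, so that $\ph(1)>0$. Now $K$ does vanish at $(1,1)$, since otherwise the implicit function theorem would continue it beyond $t_c$. A symmetric combination of $1,\xi,\zeta,\xi\zeta$ that vanishes at the origin and is positive at $(\xi,\zeta)=(4,0)$ and $(4,4)$ has the stated form.

For $|t|\leq t_c$ and $|z|=1$ we now have $|1-\ph|<1$ and $|W|\leq1$. The equality $|W|=1$ requires $|t|=t_c$ and that $tz$ and $t/z$ be positive, hence $t=\pm t_c$.
\end{proof}

For $t$ close to $t_c$ we can write
\[
K_t=k\,(\eps+\xi+\zeta+\gamma\,\xi\zeta).
\]
We set $\Lambda_{ij}(\eps,\gamma)=-\ct{z^iw^j\log(\eps+\xi+\zeta+\gamma\xi\zeta)}$. The equations defining $K$ become
\begin{equation}\label{eq:eqs}
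\log k=\Lambda_{00},\qquad\text{and}\qquad
\begin{cases}
k=t,\quad\gamma=0&\text{for }\cF,\\
\Lambda_{10}=t,\quad\Lambda_{11}=\theta t^2&\text{for }\cS .
\end{cases}
\end{equation}

\begin{lemm}\label{lem:local}
There are functions $a_{ij},b_{ij}$ analytic near $(0,\gamma_c)$, with $b_{ij}(0,\gamma)=1/(4\pi)$, such that for small $\eps\geq0$,
\[
\Lambda_{ij}(\eps,\gamma)=a_{ij}(\eps,\gamma)-b_{ij}(\eps,\gamma)\,\eps\log(1/\eps).
\]
\end{lemm}

\begin{proof}
Write $w=e^{\mathrm ib}$. The function $\xi+\zeta+\gamma\xi\zeta$ vanishes only at $a=b=0$. Near this point it equals $u_1^2+u_2^2$ in the analytic coordinates $u_1=2\sin(a/2)$ and $u_2=2\sin(b/2)\sqrt{1+\gamma u_1^2}$. The complement of a small disc $u_1^2+u_2^2\leq s_0$ gives an analytic contribution. In polar coordinates, the disc contributes $-\int_0^{s_0}\omega(s,\gamma)\log(\eps+s)\,\mathrm ds$, where $\omega$ is analytic and $\omega(0,\gamma)=1/(4\pi)$. Integrate by parts with the primitive $\int_{-\eps}^s\omega$, which is divisible by $\eps+s$. The only non-analytic term is $\log\eps\cdot\int_{-\eps}^0\omega$.
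\end{proof}

In particular \eqref{eq:eqs} holds at $t_c$ with $\eps=0$. For $\cF$, the classical integral $\ct{\log(4-X-Y)}=4G/\pi$ (see \cite{Kas}) gives $t_c=k_c=e^{-4G/\pi}$. For $\cS$, put $\lambda_1(\gamma)=\Lambda_{10}(0,\gamma)$ and $\lambda_2(\gamma)=\Lambda_{11}(0,\gamma)$.

\begin{lemm}\label{lem:lambda}
For $\gamma>-1/2$ we have $\lambda_1'>0>\lambda_2'$. Consequently $(t_c,\gamma_c)$ is the only solution of $t=\lambda_1(\gamma)$, $\theta t^2=\lambda_2(\gamma)$ with $t>0$. For $\theta=1$, it is given by \eqref{eq:mu} with $r=\sqrt{1+4\gamma_c}>1$.
\end{lemm}

\begin{proof}
For the polynomial $\xi+\zeta+\gamma\xi\zeta$ and $a\neq0$, the root $W\in(-1,1)$ satisfies
\[
\frac W{(1-W)^2}=\gamma+\frac1\xi ,
\]
and we have $\lambda_1=\ct W$ and $\lambda_2=\ct{W\cos a}$. The left-hand side increases with $W$, so $W$ decreases in $a\in(0,\pi)$. Therefore $\partial_\gamma W=(1-W)^3/(1+W)$ is positive and increasing in $a\in(0,\pi)$. This gives both signs.

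Let $\gamma>0$, $r=\sqrt{1+4\gamma}$ and $s=|\sin(a/2)|$. Then
\[
W=\frac{1+(r^2+1)s^2-2s\sqrt{1+r^2s^2}}{1+(r^2-1)s^2}.
\]
We have $\ct{1/(1+(r^2-1)s^2)}=1/r$, and the change of variable $\cos(a/2)$ gives
\[
\ct{\frac{s\sqrt{1+r^2s^2}}{1+(r^2-1)s^2}}=\frac{2(r^2+1)\arctan r-\pi}{\pi r(r^2-1)},\qquad
\ct{s\sqrt{1+r^2s^2}}=\frac{r+(r^2+1)\arctan r}{\pi r}.
\]
It follows that
\begin{equation}\label{eq:lambda}
\lambda_1=\frac{r^2+1}{r^2-1}\Big(1-\frac{4\arctan r}{\pi r}\Big),\qquad
\lambda_2=\frac{2\lambda_1-2+4/\pi}{r^2-1}.
\end{equation}
Letting $r\to1$ gives $\lambda_2(0)=2/\pi-1/2>(1-2/\pi)^2=\lambda_1(0)^2$. Hence $\gamma_c>0$ when $\theta=1$.
\end{proof}

With derivatives taken at $\gamma_c$, let $\beta=-\lambda_2'/(\lambda_1'-\lambda_2')\in(0,1)$, so that $\beta\lambda_1'+(1-\beta)\lambda_2'=0$. We define
\begin{equation}\label{eq:tau}
\tau=1\quad\text{for }\cF,\qquad\qquad \tau=\beta t_c+2(1-\beta)\theta t_c^2\quad\text{for }\cS .
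\end{equation}
For $\theta=1$ one finds $t_c\approx0.36727$ and $\tau\approx0.2997$.

\subsection{Singular expansion}\label{sub:exp}

Put $\delta=1-t/t_c$ and $L=\log(1/\eps)$. Asymptotic statements refer to $\delta\to0$ in a sector $|\arg\delta|<\vartheta$ with $\pi/2<\vartheta\leq3\pi/4$, which we may narrow when needed. On functions of $t$, primes denote derivatives with respect to $\delta$.

\begin{prop}\label{prop:exp}
The quantities $k$ and $\gamma$ are analytic functions of the pair $(\delta,\eps)$ near $(0,0)$. The function $\eps$ extends analytically in $\delta$ to the sector, where, for some constant $c_0$,
\begin{equation}\label{eq:eps}
\eps\sim\frac{4\pi\tau\,\delta}{\log(1/\delta)},\qquad
\eps'=\frac{4\pi\tau+O(\delta)}{L+c_0},\qquad
L'\sim-\frac1\delta,\qquad
\eps''\sim\frac{4\pi\tau}{\delta\log^2(1/\delta)} .
\end{equation}
\end{prop}

\begin{proof}
In \eqref{eq:eqs}, replace $\Lambda_{ij}$ by $a_{ij}-b_{ij}\eta$, where $\eta$ stands for $\eps L$ and is treated as a new variable. For $\cF$, the equation $\log t=a_{00}-b_{00}\eta$ determines $\eta$ as an analytic function of $(\delta,\eps)$, with $\partial_\delta\eta(0,0)=4\pi$. For $\cS$, the linearised equations at fixed $\eps=0$ are
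\[
\mathrm dt=\lambda_1'\,\mathrm d\gamma-\frac{\mathrm d\eta}{4\pi},\qquad
2\theta t_c\,\mathrm dt=\lambda_2'\,\mathrm d\gamma-\frac{\mathrm d\eta}{4\pi}.
\]
As $\lambda_1'\neq\lambda_2'$, the implicit function theorem makes $\gamma$ and $\eta$, and then $k$, analytic in $(\delta,\eps)$. Adding the two equations with coefficients $\beta$ and $1-\beta$ gives $\partial_\delta\eta(0,0)=4\pi\tau$.

It remains to solve $\eps\log(1/\eps)=\eta(\delta,\eps)$. Set $\eps=4\pi\tau\delta u/\log(1/\delta)$. The equation becomes $u-1=o(1)$, uniformly for $|u-1|\leq1/10$. By Rouch\'e's theorem it has a unique root there, which is analytic in $\delta$ and tends to $1$. For $\delta>0$ this root is real. It then gives the actual value of $\eps$, because $\eps\log(1/\eps)-\eta(\delta,\eps)$ is increasing for small $\eps>0$. Differentiating the equation gives $\eps'=\partial_\delta\eta/(L-1-\partial_\eps\eta)$. Hence $L'=-\eps'/\eps\sim-1/\delta$, and one more differentiation gives $\eps''\sim-\eps'L'/L$.
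\end{proof}

Let $Z=R$ for $\cF$, and $Z=t\frac{\mathrm d}{\mathrm dt}S(t,t,\theta t^2)$ for $\cS$.

\begin{prop}\label{prop:Z}
In the sector, $Z''\sim4\pi k_c\tau^2\,\delta^{-1}\log^{-2}(1/\delta)$.
\end{prop}

\begin{proof}
We show that $Z$ is an analytic function of $(\delta,\eps)$ with $\partial_\eps Z(0,0)=k_c\tau$. The result then follows from \eqref{eq:eps} and the chain rule. For $\cF$ this is clear, since $R=t(4+\eps)$.

For $\cS$, Theorem~\ref{th:exact} and \eqref{eq:dK} show that $Z-4tK_{10}-8\theta t^2K_{11}$ is a polynomial in $t$. Let $V=V_{00}+V_{10}(X+Y)+V_{11}XY$ be the partial derivative $\partial_\eps K$ at $(\delta,\eps)=(0,0)$. Then $V(1,1)=k_c$.

Take $\psi\in\cP$ with $\psi(1,1)=0$, so that $\psi/K_{t_c}$ is bounded. By Lemma~\ref{lem:local}, $\ct{\psi\log K}$ is an analytic function of $(k,\gamma,\eps,\eta)$ whose derivative in $\eta$ vanishes at $\eps=0$. Its other derivatives there are obtained by differentiating under the integral. This function is constant at fixed $t$, so $\ct{\psi V/K_{t_c}}=0$. The choice $\psi=K_{t_c}$ gives $V_{00}=0$, and the choice $\psi=\xi\zeta$ gives $V_{10}\lambda_1'+V_{11}\lambda_2'=0$. Hence $4V_{10}=k_c\beta$ and $4V_{11}=k_c(1-\beta)$, and the claim follows from \eqref{eq:tau}.
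\end{proof}

\subsection{Proof of Theorem~\ref{th:asym}}\label{sub:transfer}

We do not need to decide whether there are dominant singularities other than $\pm t_c$.

\begin{lemm}\label{lem:transfer}
Let $F$ be an even series with nonnegative coefficients that converges for $|t|<t_c$. Suppose that near each $t_0\neq\pm t_c$ of modulus $t_c$, it is given by a meromorphic function of $(t,K_t)$. Suppose also that $F$ extends to the sector, and that there
\[
(-\partial_\delta)^jF\sim c\,\delta^{-1}\log^b(1/\delta)
\]
for some $j\geq1$, $b\in\mathbb Z$ and $c>0$. Then $[t^n]F\sim2c\,t_c^{-n}n^{-j}\log^bn$ for even $n$.
\end{lemm}

\begin{proof}
Fix $t_0$ as in the statement. By Proposition~\ref{prop:crit}, the equations defining $K$ are holomorphic in $(t,K)$ near $(t_0,K_{t_0})$. For $|t|<t_c$ close to $t_0$, the graph of $t\mapsto K_t$ lies in one irreducible component of their zero set. The Jacobian determinant along the graph is holomorphic in the open disc and nonzero at $t=0$, so it does not vanish identically. This component is therefore a curve, on which $t$ is not constant. It follows that $K_t$, and hence $F$ and its derivatives, have convergent Puiseux expansions at $t_0$.

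By positivity, the derivative of $F$ of order $j-1$ is bounded in the open disc by a power of $\log(1/(t_c-|t|))$ as $|t|\to t_c$. Its Puiseux expansion thus has no negative exponent. So the derivative of order $j$ is $O(|t-t_0|^{-1+e})$ for some $e>0$.

By compactness, $F$ has finitely many singularities on the circle, and extends to a larger disc indented at these points. We apply the transfer theorems \cite[Sections VI.3--VI.5]{FS} to $(-\partial_\delta)^jF$. After multiplication by $t_c^n$, each $t_0$ contributes $O(n^{-e})$ to its $n$-th coefficient, and $t_c$ contributes $(c+o(1))\log^bn$. The point $-t_c$ doubles this last term for $n$ of the right parity.
\end{proof}

Applying the lemma to $Z$ gives, for even $n$,
\begin{equation}\label{eq:Zn}
[t^n]Z\sim8\pi k_c\tau^2\,\frac{t_c^{-n}}{n^2\log^2n}.
\end{equation}
For $\cF$ we have $[t^n]Z=(n-1)f_n$ and $k_c=t_c=e^{-4G/\pi}$, which proves the first estimate. For $\cS$, the coefficient $[t^{n+4}]Z$ is $n+4$ times the sum of $\theta^c$ over the discs of perimeter $n$. This proves the second estimate for every $\theta$, with
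\[
\mu=1/t_c,\qquad C=8\pi\tau^2t_c^{-4}\exp\Lambda_{00}(0,\gamma_c).
\]
Finally, the expansion of a D-finite function at a singularity contains only nonnegative integer powers of the logarithm \cite{FGS}. So Proposition~\ref{prop:Z} rules out D-finiteness. \qed

\begin{rema}
As $\theta\to0$ the sides become long, and one expects generic shapes to dominate. In a generic shape, each additional convex vertex comes with one more width and one more height, and so with a factor close to $\kappa/(1-t^2)^2$. By \eqref{eq:lambda}, the critical value $\lambda_2/(1-\lambda_1^2)^2$ of this factor tends to $1/(4\pi)$ as $r\to\infty$. This is consistent with the growth constant in \cite{Budd,BE1}.
\end{rema}

\section{The area of a large flat disc is concentrated}

Let $F_1$ and $F_2$ be the series of discs, weighted as in the previous section, with an extra factor equal to the area and to its square respectively.

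\subsection{Generating series of the first two moments}

Let $\sN$ be the operator $z^j\mapsto|j|z^j$. We put $m=\log M$ and $d=z\partial_z\log\ph=(\sN m+z\partial_zm)/2$. For $\cF$, define
\[
\Xi=-\frac{t^2}2\ct{e^{-m}\sN m},\qquad J=\frac{t^2}2\big(e^{-m}\sN m-\sN e^{-m}\big),\qquad \Xi_2=t^2\ct{e^{-m}d\bar d}.
\]
For $\cS$, define
\[
\Xi=1-\ct{e^m}+\frac12\ct{e^m\sN m},\quad J=\frac12\big(e^m\sN m+\sN e^m\big)-e^m,\quad \Xi_2=1-\ct{e^m(d-1)(\bar d-1)}.
\]
In both cases $J$ is the gradient of $\Xi$: a variation $\mathrm dm$ changes $\Xi$ by $\ct{J\,\mathrm dm}$.

\begin{prop}\label{prop:moments}
Let $V\in\cP$ be defined by $\ct{\psi(J-V)/K}=0$ for all $\psi\in\cP$. Then
\[
F_1=\Xi\qquad\text{and}\qquad F_2=\Xi_2+\ct{J(J-V)/K}.
\]
\end{prop}

\begin{proof}
Give each square an extra weight $q=e^s$. We first write the deformed equations as the critical point equations of a functional $\cA$.

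For $\cF$, equation \eqref{eq:C} becomes $C=t^2[\ph(qz)^{-1}\bar\ph^{-2}]_{>0}$. With $a_\ell=[z^\ell]\ph^{-1}$, it says that
\[
\cA=\sum_{j\geq1}C_j^2-t^2\sum_{\ell\geq0}q^\ell a_\ell^2
\]
is stationary in the $C_j$. Equivalently, $\cA$ is stationary in the invariant $m$, subject to $\ct m=0$. Since $[z]m=-t-C_1$, we have, up to a term independent of $m$,
\[
\cA=\ct{e^m-t^2e^{-m}+tXm}-s\,\Xi-\tfrac{s^2}2\Xi_2+O(s^3).
\]
The discs with a marked square are counted by $t^2\sum_\ell\ell q^\ell a_\ell^2=-\partial_s\cA$.

For $\cS$ we now have $D_j=[\alpha(qz)B^j]_{>0}$ and $\ph=1-xz-z\alpha(qz)$. The equations \eqref{eq:sys}, in the form $\chi P=\kappa+D_1$ and $\alpha=D_2+\chi P^2$, are unchanged, and so is \eqref{eq:cong}. Write $\ph_j$ and $\alpha_j$ for the coefficients of $z^j$, so that $\ph_{\ell+1}=-q^\ell\alpha_\ell$ for $\ell\geq1$. By \eqref{eq:cong},
\[
\cA=\sum_{\ell\geq1}q^{-\ell}\ph_{\ell+1}^2+\ct{\ph\bar\ph W^2}
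\]
is stationary in the $\ph_j$ and in the coefficients of $z^j+z^{-j}$ in $W$, for $j\geq2$. The coefficients of $1$ and $X$ in $m$ and in $W$ do not depend on $s$. Up to a constant,
\[
\cA=\ct{e^m(1+W^2)}-s\,\Xi-\tfrac{s^2}2\Xi_2+O(s^3).
\]
The discs with a marked square are counted by $\sum_\ell\ell q^\ell\alpha_\ell^2=-\partial_s\cA$.

Let a dot denote the derivative in $s$ at $0$. In both cases we get $F_1=\Xi$ and $F_2=\Xi_2+\ct{J\dot m}$. Define $K$ by \eqref{eq:fact} for every $s$, with $W=t/M$ for $\cF$. Differentiating the stationarity conditions gives $\dot K-J\in\cP$. The quantities $\ct{\psi\log K}$, for $\psi\in\cP$, do not depend on $s$. Hence $\dot K=J-V$. Finally $m=\ct{\log K}_w$, so that $\dot m=\ct{(J-V)/K}_w$.
\end{proof}

As long as $K$ has no zero on the torus, $m$ is analytic near the circle $|z|=1$ and depends holomorphically on $K$. So $F_1$ and $F_2$ are analytic on $[0,t_c)$, and converge for $|t|<t_c$ by Pringsheim's theorem. They are also meromorphic functions of $(t,K_t)$, as Lemma~\ref{lem:transfer} requires.

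\subsection{Three singular integrals}

Let $\delta$ lie in the sector. By \eqref{eq:eps}, $\arg\eps$ stays away from $\pm\pi$. Put
\[
\rho=\sqrt{\eps+\xi},\qquad \sigma=\sqrt{\rho^2+4+4\gamma(\rho^2-\eps)} .
\]
Then $|\rho|$ is of order $|a|+|\eps|^{1/2}$. Since $K(z,1)=k\rho^2$ and $K(z,-1)=k\sigma^2$,
\begin{equation}\label{eq:rho}
M=\frac{k(\rho+\sigma)^2}4,\qquad W=\frac{\sigma-\rho}{\sigma+\rho},\qquad g:=\ct{1/K}_w=\frac1{k\rho\sigma}.
\end{equation}
As $\gamma_c>-1/2$, the functions $\sigma^{\pm1}$, $M^{\pm1}$ and $m$ are holomorphic in $(\rho,k,\gamma,\eps)$ for $\rho$ near $[0,2]$.

We write $*$ for any quantity of the form $\mathrm{constant}+O(|\delta|^e)$ with $e>0$. Let $\cV$ be the set of functions of $a$, depending on $\delta$, that converge in every $L^p$ with $p<\infty$ at some rate $O(|\delta|^{e})$, $e=e(p)>0$. It is an algebra, and $\ct v=*$ for $v\in\cV$. It contains the holomorphic functions above, as well as $a/\rho$ and $\partial_a\rho=(\sin a)/\rho$. By the inequalities of M.~Riesz and of Hardy, it is stable under the Hilbert transform and under $v\mapsto a^{-1}\int_0^av$. Since $\sN$ is the Hilbert transform composed with $\partial_a$, the function $Q=\sN\rho$ belongs to $\cV$.

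\begin{lemm}\label{lem:int}
We have $J\in\cV$, $\Xi=*$ and $\Xi_2=*$. Moreover,
\[
\ct g=\frac L{4\pi k_c}+*,\qquad
\ct{Jg}=-\frac{L^2}{8\pi^2}+*L+*,\qquad
\ct{J^2g}=\frac{k_cL^3}{12\pi^3}+*L^2+O(L).
\]
\end{lemm}

\begin{proof}
Let $u$ be one of $m$, $M$, $1/M$, and let $u_1$ be its derivative in $\rho$ at $\rho=0$. Then $\partial_a(u-u_1\rho)$ is $\sin a$ times a holomorphic function of $\rho$, so $\partial_a^2(u-u_1\rho)\in\cV$. The two stability properties give $\sN(u-u_1\rho)\in*+a\cV\subset*+\rho\cV$. By \eqref{eq:rho}, the three values of $u_1$ are $1$, $k_c$ and $-1/k_c$, up to $O(\delta)$. Recalling that $k=t$ for $\cF$, we find in both cases
\begin{equation}\label{eq:Jg}
J\in\big(k_c+O(\delta)\big)Q+*+\rho\cV,\qquad
g\in\Big(\frac1{4k_c}+O(\delta)\Big)\Gamma+\cV,
\end{equation}
where the terms $O(\delta)$ do not depend on $a$, and
\[
\Gamma=\frac{2\cos^2(a/2)}\rho=\cot(a/2)\,\partial_a\rho .
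\]
The same computation shows that $\sN m$ and $d$ belong to $\cV$, which proves the first three claims.

Put $\varpi=\ct\Gamma$. The change of variable $s=2\sin(a/2)$ gives
\[
\varpi=\frac2\pi\int_0^2\frac{\sqrt{1-s^2/4}}{\sqrt{\eps+s^2}}\,\mathrm ds=\frac L\pi+* .
\]
The function $\Pi=Q-\mathrm i\,\partial_a\rho$ contains only positive powers of $z$, and so do $\Pi^2$ and $\Pi^3$. For any smooth function $\Theta$ with this property, $\ct{\cot(a/2)\,\Theta_{\rm odd}}=\mathrm i\,\Theta(z=1)$, where $\Theta_{\rm odd}$ is the odd part in $a$. Indeed $\ct{\cot(a/2)\sin ja}=1$ for $j\geq1$. Taking $\Theta=\Pi,\Pi^2,\Pi^3$ in turn, we obtain $\Pi(1)=-\varpi$ and
\[
\ct{Q\Gamma}=-\frac{\varpi^2}2,\qquad
\ct{Q^2\Gamma}=\frac{\varpi^3}3+\frac13\ct{(\partial_a\rho)^2\,\Gamma}=\frac{\varpi^3}3+O(L).
\]
Since $\rho\Gamma\in\cV$, inserting these values in \eqref{eq:Jg} proves the lemma.
\end{proof}

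\subsection{Proof of Theorem~\ref{th:area}}

If $\psi$ is one of $\xi,\zeta,\xi\zeta$, then $\ct{\psi/K}_w\in\cV$. Indeed, $\xi g\in\cV$ and $\ct{\zeta/K}_w=2(1-W)g=4/(k\sigma(\sigma+\rho))$.

\medskip\noindent\textbf{The first moment.}
We have $F_1'=\ct{JK'/K}+*$, where the last term comes from the explicit dependence of $\Xi$ on $t$. By Proposition~\ref{prop:exp}, $K'$ is the sum of $(k\eps)'=k_c\eps'+O(\delta)$ and of a combination of $\xi,\zeta,\xi\zeta$ whose coefficients are constants up to $O(1/L)$. By Lemma~\ref{lem:int} and \eqref{eq:eps}, there is a constant $c_1$ such that
\[
F_1'=-\frac{k_c\tau}{2\pi}L+c_1+O(1/L).
\]
The error term is analytic, so Cauchy's estimate bounds its derivative in a narrower sector. This gives $F_1''\sim k_c\tau/(2\pi\delta)$. By Lemma~\ref{lem:transfer}, for even $n$,
\begin{equation}\label{eq:F1}
[t^n]F_1\sim\frac{k_c\tau}{\pi}\,\frac{t_c^{-n}}{n^2}.
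\end{equation}

\noindent\textbf{The second moment.}
For $\cF$ we have $\ct{JV/K}=\ct{Jg}^2/\ct g$. For $\cS$, write the form $\ct{\psi_1\psi_2/K}$ in the basis $1,\xi,\zeta,\xi\zeta$. Its first entry is $\ct g$ and all the others are $*$. The block indexed by $\xi,\zeta,\xi\zeta$ has a positive definite limit, and $\ct{J\psi/K}=*$ for these three polynomials. Taking a Schur complement, we get in both cases
\[
\ct{JV/K}=\frac{(\ct{Jg}+*)^2}{\ct g+*}+*=\frac{k_cL^3}{16\pi^3}+*L^2+O(L).
\]
So $F_2$ extends analytically to the sector and, for some constant $c_2$,
\[
F_2=\frac{k_cL^3}{48\pi^3}+c_2L^2+O(L).
\]
Differentiating as before gives $-F_2'\sim k_c\log^2(1/\delta)/(16\pi^3\delta)$. Hence, for even $n$,
\begin{equation}\label{eq:F2}
[t^n]F_2\sim\frac{k_c}{8\pi^3}\,\frac{t_c^{-n}\log^2n}{n}.
\end{equation}

By \eqref{eq:Zn}, the series of discs itself has $n$-th coefficient equivalent to $8\pi k_c\tau^2t_c^{-n}/(n^3\log^2n)$. The shift of $n$ by $4$ for $\cS$ is common to the three series. Dividing \eqref{eq:F1} and \eqref{eq:F2} by this coefficient, we find
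\[
\mathbb E[A_n]\sim\frac{n\log^2n}{8\pi^2\tau}\qquad\text{and}\qquad
\mathbb E[A_n^2]\sim\frac{n^2\log^4n}{64\pi^4\tau^2}.
\]
The second equivalent is the square of the first, which proves the convergence in $L^2$. \qed

\end{document}
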